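# The Diffeomorphism Type of Weighted Homogeneous Links, and Einstein Metrics on Sphere Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the oriented diffeomorphism type of the link of an arbitrary isolated weighted homogeneous hypersurface singularity, in every dimension at least five, from its weights and degree. The main step is a localization formula for the Seifert form. It yields the linking form in dimensions $4k-1$ and the quadratic invariants in dimensions $4k+1$. As an application we show that infinitely many $S^3$-bundles over $S^4$, among them infinitely many principal bundles, carry Sasakian-Einstein metrics.

## 0. Introduction

Since the work of Boyer and Galicki [BG], links of weighted homogeneous polynomials have been a principal source of Einstein metrics in odd dimensions. Their method has two halves. One finds a Kähler-Einstein metric on the quotient orbifold, and one identifies the link as a manifold. In dimension five the second half reduces to homology by Smale's theorem, and the homology is known [MO, BG, Ko].

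In higher dimensions the second half has been carried out only for special classes, most notably homotopy spheres [Bri, Le, BGK, LST]. Orlik [Or] conjectured a formula for the homology. It was proved by Randell [Ra] for Brieskorn-Pham polynomials and by Hertling and Mase [HM] for sums of chain and cycle type polynomials. Cuadros and Lope [CL] used the latter result for 1673 of the 1936 Einstein 7-manifolds on the Johnson-Kollár list. But homology does not identify the manifold. One also needs the linking form or a quadratic invariant [Wa, Du], and we know of no general formula for either, even conjecturally. In this paper we compute them for all links.

Let $f$ be a weighted homogeneous polynomial in $N=n+1$ variables, with weights $w_i$, degree $d$, and an isolated critical point at the origin. Its link $L$ has dimension $2n-1$. Let $N_k$ be the number of weights divisible by $k$. For $k\mid d$ define rational numbers $\alpha$, with multiplicity, by
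$$\sum_\alpha s^\alpha=\prod_{k\mid w_i}\frac{s^{w_i/d}-s}{1-s^{w_i/d}}.$$
Let $\kappa_k$ be the number of integral $\alpha$, and put $\tau_k=\sum_{\alpha\in\mathbb Z}(-1)^\alpha$. For $k=1$ put also $\sigma=\sum_{\alpha\notin\mathbb Z}(-1)^{\lfloor\alpha\rfloor}$.

For $n$ even, $W(\Lambda)$ denotes the parallelizable $2n$-dimensional handlebody with even intersection lattice $\Lambda$, and $\Sigma=\partial W(E_8)$. For $n$ odd, $\Sigma_K$ is the Kervaire sphere and $T_1S^n$ the unit tangent bundle. For $T=\bigoplus(\mathbb Z/m_i)^2$, the manifold $M_T$ is the boundary of the handlebody built from pairs of $n$-spheres with trivial normal bundles and intersection numbers $m_i$.

**Theorem A.** *Let $n\ge3$.*

1. *The group $H_{n-1}(L)$ has rank $\kappa_1$. Its $p$-torsion is $\bigoplus_{j\ge1}\mathbb Z/p^{\epsilon_j}$, where $\epsilon_j$ is the number of divisors $k\in\{p,p^2,\dots\}$ of $d$ with $N-N_k$ odd and $\kappa_k\ge j$.*

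2. *Let $n$ be even. The linking form $\lambda$ of $L$ is given at odd primes by the closed formula of Theorem 3.4, and at the prime $2$ by the recursion of Theorem 3.3. If $\Lambda$ is any nondegenerate even lattice with discriminant form $-\lambda$ and signature $\sigma(\Lambda)\equiv\sigma \pmod 8$, then*
$$L\cong\partial W(\Lambda)\ \#\ \kappa_1(S^{n-1}\times S^n)\ \#\ \tfrac{\sigma-\sigma(\Lambda)}8\,\Sigma .$$

3. *Let $n$ be odd, let $T$ be the torsion of $H_{n-1}(L)$, and let $2^a$ be the exact power of $2$ dividing $d$. If $N_1,N_2,N_4,\dots,N_{2^a}$ are all even and $N_{2^a}=2N_{2^{a+1}}$, then*
$$L\cong M_T\ \#\ (\kappa_1-1)(S^{n-1}\times S^n)\ \#\ T_1S^n .$$
*Otherwise $L\cong M_T\,\#\,\kappa_1(S^{n-1}\times S^n)\,\#\,c\,\Sigma_K$, where $c\in\mathbb Z/2$ is computed in Proposition 4.3.*

Part (1) is Orlik's formula in a different notation. Parts (2) and (3) are the main content.

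Let $P_m$ be the principal $S^3$-bundle over $S^4$ with Euler number $m$, oriented as the boundary of the disc bundle with intersection form $\langle m\rangle$.

**Theorem B.**

1. *For every odd $m\ge5$ the manifold $P_m\,\#\,\frac{m^3-m}{24}\Sigma$ admits a Sasakian-Einstein metric. It is diffeomorphic to an $S^3$-bundle over $S^4$ with Euler number $m$ whenever $m\not\equiv\pm3 \pmod 7$, and to $P_m$ itself whenever $672\mid m^3-m$.*

2. *For every even $n\ge4$, infinitely many pairwise homotopy inequivalent $S^{n-1}$-bundles over $S^n$ are homeomorphic to Sasakian-Einstein manifolds.*

We know of only finitely many $S^3$-bundles over $S^4$ previously shown to be Einstein. They include the Milnor spheres [BGK] and the Berger space [GKS].

The proof of Theorem A studies the monodromy one prime at a time, by restricting to fixed subspaces. That fixed loci govern torsion is the lesson of Smith theory, and it underlies [Ra] and [Ko]. Our additional observation is that the Seifert form is an equivariant cup product, so it localizes with an Euler class as in the Atiyah-Bott formula. The determinant and signature of a global lattice then supply the information that localization loses. The passage from forms to manifolds follows Wall [Wa] and Durfee [Du].

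## 1. The Seifert Form of a Weighted Homogeneous Polynomial

For the induction we allow any $N\ge0$ and do not assume the weights coprime. The circle acts on $V=\mathbb C^N$ with weights $w_i$, and its subgroup $G=\mu_d$ preserves $f$.

For $k\mid d$ let $f_k$ be the restriction of $f$ to the fixed subspace of $\mu_k$. We give it the weights $w_i/k$ and the degree $d/k$. Along this subspace the gradient of $f$ is tangent to it, so $f_k$ again has an isolated critical point. The numbers $\alpha$ of the Introduction form the spectrum of $f_k$.

Let $D\subset V$ be the unit ball, $S=\partial D$, and $S_\pm=S\cap\{\pm\operatorname{Re}f\ge0\}$. Each $S_\pm$ is homotopy equivalent to the Milnor fibre $F$. So by [Mi] the cohomology of $(D,S_+)$ is a single free group
$$H=H^N(D,S_+).$$
For $N=0$ we have $H=\mathbb Z$.

The element $\rho=e^{\pi i/d}$ of the circle interchanges $S_+$ and $S_-$. Put $t=\rho_*^2$ and $\nu=1+t+\dots+t^{d-1}$, and define
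$$\theta(x,y)=\langle x\cup\rho_*y,[D]\rangle,\qquad x,y\in H. \tag{1.1}$$
This form is $t$-invariant, and it is unimodular by Poincaré-Lefschetz duality. Graded commutativity gives
$$\theta(y,x)=(-1)^N\theta(tx,y). \tag{1.2}$$

Duality identifies $H$ with $H_N(D,S_-)=\tilde H_n(F)$. Then $t^{\pm1}$ is the monodromy, and $\theta$ is the linking number of cycles on opposite pages. Thus $\theta$ is the Seifert form, up to transposition and a sign depending only on $N$. Consequently, up to such a sign, the intersection form of $F$ is
$$Q(x,y)=\theta(x,y)+(-1)^n\theta(y,x)=\theta((1-t)x,y), \tag{1.3}$$
and $H_{n-1}(L)=\operatorname{coker}(1-t)$ for $n\ge2$.

We fix the signs using the quadric $\sum z_i^2$. There $H$ is generated by the Thom class in the real directions, which $\rho=i$ carries to the Thom class in the imaginary directions. So $\theta=\langle(-1)^{N(N-1)/2}\rangle$. For $n$ even the vanishing cycle has self-intersection $2(-1)^{n/2}$, so (1.3) is exactly the intersection form.

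We use two results from Hodge theory. For $n$ even, $Q$ has signature $\sigma$ [St]. For $N$ even, $\theta$ is symmetric on $H^G$, and its signature there is $\sum_{\alpha\in\mathbb Z}(-1)^\alpha$, up to a sign depending only on $N$ [St, Ne]. The quadric shows that this sign is $+$.

For a lattice $\Lambda$ let $b(\Lambda)$ be the $\mathbb Q/\mathbb Z$-valued discriminant form of its nondegenerate quotient. Let $\Lambda(c)$ be $\Lambda$ with its form multiplied by $c$. We write $\langle a/m\rangle$ for the form $axy/m$ on $\mathbb Z/m$. For $n$ even, the linking form of $L$ is $\lambda=-b(Q)$. Identifying $H$ with its dual through $\theta$, we obtain
$$b(Q)(x,y)=\theta(x,y'),\qquad y=(1-t)y',\quad y'\in H\otimes\mathbb Q, \tag{1.4}$$
on the group $\ker\nu/(1-t)H=\operatorname{Tors}\operatorname{coker}(1-t)$.

**Lemma 1.5.** *For $N$ even let $P(f)$ be $H/\ker\nu$ with the form $(x,y)=\theta(\nu x,y)$. This is a nondegenerate symmetric lattice of rank $\kappa_1$ and signature $\tau_1$. Its discriminant form is $\theta/d$ on $H^G/\nu H$.*

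*Proof.* Symmetry follows from (1.2). The form $\theta$ identifies the dual lattice with $H^G$, and the adjoint map with $\nu$. For $x,y\in H^G$ we have $(x/d,y/d)=\theta(x,y)/d$. ∎

## 2. Localization to Fixed Subspaces

Let $u\in H^2(BG)$ be the Euler class of the standard character. Write $\hat H^*_G=H^*_G[u^{-1}]$ for equivariant Tate cohomology [Bro]. It is 2-periodic and killed by $d$. Put
$$\mathcal A^j(f)=\hat H^j_G(D,S_+),\qquad j\in\mathbb Z/2 .$$
The Borel spectral sequence has a single row, so $\mathcal A^j(f)=\hat H^{j-N}(G;H)$. That is,
$$\mathcal A^N(f)=H^G/\nu H,\qquad \mathcal A^{N+1}(f)=\ker\nu/(1-t)H. \tag{2.1}$$

Let $U\in H^{2N}_G(D,S)$ be the Thom class of $V$. For $x,y\in\mathcal A^0(f)$ we have $x\cup\rho_*y=c\,u^jU$ with $c\in\mathbb Z/d$. We define
$$\beta(f)(x,y)=c/d\in\mathbb Q/\mathbb Z .$$

Fix a prime $p\mid d$. Let $f^\flat$ denote $f_p$ taken with the *original* weights and degree, so that $G$ acts on its variables with $\mu_p$ in the kernel. Put $e=\prod_{p\nmid w_i}w_i$.

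**Lemma 2.2.** *Restriction $\mathcal A^j(f)\to\mathcal A^j(f^\flat)$ is an isomorphism on $p$-primary parts, and it satisfies*
$$\beta(f^\flat)(x|,y|)=e\,\beta(f)(x,y).$$
*For $p=2$ the same holds with coefficients in $\mathbb F_2$.*

*Proof.* The pair $(D,S_+)$ is semialgebraic, hence a finite $G$-CW pair. Its $\mu_p$-fixed pair is the corresponding pair for $f^\flat$. Since $G$ is cyclic, every other cell has stabilizer of order prime to $p$, and contributes nothing to $p$-primary Tate cohomology.

Restriction commutes with cup products and with $\rho$. It sends $U$ to the Thom class of the fixed subspace times the Euler class of the normal representation. That Euler class is $e\,u^{N-N_p}$. ∎

**Proposition 2.3.** *For $N$ even, $\beta(f)=b(P(f))$. For $N$ odd, $\beta(f)=-b(Q)$.*

*Proof.* For $N$ even, represent classes in $H^N_G(D,S_+)=H^G$. Their product is $\theta(x,y)U$, and Lemma 1.5 applies.

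For $N$ odd, the product is the cup product $\hat H^1(G;H)\times\hat H^1(G;H)\to\mathbb Z/d$ formed with $\theta$. By [CE, XII.7], for $x,y\in\ker\nu$ it equals
$$\pm\sum_{0\le i<j<d}\theta(t^ix,t^jy)=\pm\sum_{k=1}^{d-1}(d-k)\,\theta(x,t^ky). \tag{2.4}$$
The sign comes from conventions and the Koszul rule. It is the same for all $d$ and all odd $N$.

We have $(1-t)\sum_k(d-k)t^k=dt-\nu$. So with $y=(1-t)y'$, the sum in (2.4) equals $d\,\theta(x,ty')$, which is congruent to $d\,\theta(x,y')$ modulo $d$. By (1.4), $\beta(f)=\pm b(Q)$ with a universal sign.

To find the sign, take $f=z_0z_1+z_2^3$ with weights $(1,2,1)$ and $d=3$. The fixed subspace is $0$ and $e=2$, so Lemma 2.2 gives $\beta(f)\cong\langle2/3\rangle$. On the other hand $Q$ is the negative definite $A_2$ lattice, with $b(Q)=\langle-2/3\rangle$. These two forms are not isometric, so the sign is minus. ∎

It remains to compare $f^\flat$ with $f_p$. They have the same $H$, $t$ and $\theta$, but the norm $\nu$ of $f^\flat$ is $p$ times that of $f_p$. Hence
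$$\mathcal A^{N_p+1}(f^\flat)=\mathcal A^{N_p+1}(f_p),\qquad P(f^\flat)=P(f_p)(p)\quad(N_p\text{ even}). \tag{2.5}$$
Moreover, write $\mathcal A^{N_p}(f_p)=\bigoplus_{j=1}^{\kappa_p}\mathbb Z/m_j$ with $m_j\ge1$, which is possible by (2.1). Then $\mathcal A^{N_p}(f^\flat)=\bigoplus_{j=1}^{\kappa_p}\mathbb Z/pm_j$. Lemma 2.2 and induction on the power of $p$ in $d$ now give:

**Corollary 2.6.** *The $p$-primary part of $\mathcal A^i(f)$ is $\bigoplus_{j\ge1}\mathbb Z/p^{\epsilon_j}$, where $\epsilon_j$ counts the divisors $k\in\{p,p^2,\dots\}$ of $d$ with $N_k\equiv i \pmod 2$ and $\kappa_k\ge j$.*

## 3. The Linking Form

By (2.5) the induction needs the lattice $P(f)$, and not only its discriminant form. We first determine its parity.

**Proposition 3.1.** *Let $N$ be even. The lattice $P(f)$ is odd if and only if $d$ is odd and $N=2N_2$.*

*Proof.* The case $N=0$ is clear, since then $P(f)=\langle d\rangle$. Assume $N>0$.

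By (1.2), $\theta(t^kx,x)=\theta(t^{1-k}x,x)$. For $d$ even the involution $k\mapsto1-k$ of $\mathbb Z/d$ has no fixed point, so $(x,x)=\sum_k\theta(t^kx,x)$ is even.

For $d$ odd it has one fixed point. With $s=\rho^d$, the element $-1$ of the circle, we get
$$(x,x)\equiv\langle x\cup s_*x,[D]\rangle \pmod 2 .$$
Call the variables of odd weight $\xi_j$ and those of even weight $\eta_i$. Then $V^s=\{\xi=0\}$ and
$$f=\sum_j\xi_jg_j(\eta)+(\text{terms of order}\ge3\text{ in }\xi).$$
The $g_j$ have no common zero except $0$, so $2N_2\le N$.

Represent the class dual to $x$ by an $N$-disc $C$ mapped to $D$ in general position, with boundary in the interior of $S_-$. The intersections of $C$ with $sC$ are interchanged in pairs by $s$, except for the points where $C$ meets $D^s=D\cap V^s$. If $2N_2<N$ there are no such points, and $P(f)$ is even.

Suppose $2N_2=N$. At each such point the tangent plane of $C$ is complementary to both eigenspaces of $s$, so $C$ and $sC$ meet transversally there. Hence $(x,x)\equiv C\cdot D^s \pmod 2$. By duality it remains to show that the $n$-sphere $\partial D^s$ is nonzero in $H_n(S_+;\mathbb F_2)$.

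We may replace $f$ by $f_\varepsilon=\varepsilon^{-1}f(\varepsilon\xi,\eta)$, which tends to $f_0=\sum\xi_jg_j$ as $\varepsilon\to0$. Put $F_\varepsilon=f_\varepsilon^{-1}(1)$. The variety $F_0$ is an affine bundle over $V^s\setminus0$. It is therefore homotopy equivalent to the sphere
$$Y=\{(\bar g(\eta)/|g(\eta)|^2,\eta):|\eta|=1\}.$$
Choose a large ball $B\supset Y$ whose boundary is transverse to $F_0$. For small $\varepsilon$ we have $F_\varepsilon\cap B\cong F_0\cap B$, and $Y$ deforms to a sphere $Y_\varepsilon$ that is nonzero modulo $2$ in $F_\varepsilon\cap B$.

By the Andreotti-Frankel argument, $F_\varepsilon$ is obtained from $F_\varepsilon\cap B$ by attaching cells of dimension at most $n$. So $Y_\varepsilon$ stays nonzero in $H_n(F_\varepsilon;\mathbb F_2)$. Finally, shrinking $\xi$ to $0$ is a homotopy from $Y$ to $\partial D^s$ inside $\{\operatorname{Re}f_\varepsilon\ge0\}\setminus0$, and this set is homotopy equivalent to $F_\varepsilon$. ∎

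We use the following results of Nikulin [Ni, §§1.3, 1.9, 1.11, 1.16].

**Theorem 3.2.** *The genus of a nondegenerate lattice is determined by its rank, signature, parity and discriminant bilinear form. Two nondegenerate even lattices with isometric discriminant bilinear forms, and signatures congruent modulo $8$, become isometric after adding even unimodular lattices.*

**Theorem 3.3.** *The form $\beta(f)$ and, for $N$ even, the genus of $P(f)$ are given by the following recursion on the degree.*

- *(a) If $p\nmid d$, then $\beta(f)_p=0$.*
- *(b) If $p\mid d$ and $e=\prod_{p\nmid w_i}w_i$, then*
$$\beta(f)_p\cong\begin{cases}e\cdot\beta(f_p)_p,&N_p\text{ odd},\\ e\cdot b\big(P(f_p)(p)\big)_p,&N_p\text{ even}.\end{cases}$$
- *(c) For $N$ even, $P(f)$ lies in the unique genus of rank $\kappa_1$, signature $\tau_1$ and discriminant form $\beta(f)$, with the parity given by Proposition 3.1.*

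*For $n$ even, the linking form of $L$ is $\beta(f)$.*

*Proof.* Part (a) holds because $d$ kills $\mathcal A^0(f)$. Part (b) combines Lemma 2.2, Proposition 2.3 and (2.5). Note that scaling a $p$-primary form by $e$ or by $e^{-1}$ gives isometric results. Part (c) follows from Lemma 1.5, Proposition 2.3, Proposition 3.1 and Theorem 3.2. The recursion closes because $b(P(f_p)(p))$ depends only on the genus of $P(f_p)$. The last statement is Proposition 2.3. ∎

As a check, take $D_5$, that is $f=x^4+xy^2+z^2$ with weights $(2,3,4)$ and $d=8$. Here $f_2=x^4+z^2$, $P(f_2)=\langle-2\rangle$ and $e=3$. We get $\lambda=\langle-3/4\rangle=\langle1/4\rangle$, which is indeed minus the discriminant form of the negative definite $D_5$ lattice.

At odd primes the recursion can be solved. Fix an odd prime $p$. Let $k_1<\dots<k_r$ be the divisors $k\in\{p,p^2,\dots\}$ of $d$ with $N_k$ even, and put $\kappa_{k_{r+1}}=0$. For such a $k$, let $E_k$ be the product of the prime-to-$p$ parts of the weights not divisible by $k$. Let
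$$A_k=\prod q^{\,\kappa_{kq^l}},$$
the product running over all primes $q\ne p$ and all $l\ge1$ with $q^l\mid d$ and $N_{kq^l}$ even.

**Theorem 3.4.** *Let $n$ be even and $p$ odd. Then $\lambda_p$ is the orthogonal sum of forms $p^{-i}B_i$ on $(\mathbb Z/p^i)^{\kappa_{k_i}-\kappa_{k_{i+1}}}$, for $1\le i\le r$. The symmetric matrices $B_i$ are determined up to equivalence by the Legendre symbols*
$$\prod_{j\ge i}\left(\frac{\det B_j}{p}\right)=\left(\frac{(-1)^{(\kappa_k-\tau_k)/2}\,E_k^{\kappa_k}\,A_k}{p}\right),\qquad k=k_i .$$

*Proof.* Put $R_i=P(f_{k_i})(E_{k_i})\otimes\mathbb Z_p$ and $R_{r+1}=0$. Repeated use of Theorem 3.3(b) gives
$$\lambda_p\cong b(R_1(p)),\qquad b(R_i)\cong b(R_{i+1}(p)).$$
For odd $p$, the discriminant form of a $\mathbb Z_p$-lattice determines all its Jordan constituents except the unimodular one. So $R_i\cong U_i\oplus R_{i+1}(p)$ with $U_i$ unimodular of rank $\kappa_{k_i}-\kappa_{k_{i+1}}$.

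Hence $\lambda_p=\bigoplus b(U_i(p^i))$, and the prime-to-$p$ part of $\det R_i$ is $\prod_{j\ge i}\det U_j$ up to squares. By Lemma 1.5,
$$\det P(f_k)=(-1)^{(\kappa_k-\tau_k)/2}\,|\mathcal A^0(f_k)| .$$
By Corollary 2.6, the prime-to-$p$ part of $|\mathcal A^0(f_k)|$ is $A_k$. ∎

## 4. The Quadratic Invariants in Dimension $4k+1$

Now let $N$ be even. Then $Q$ is skew and has the quadratic refinement $q(x)=\theta(x,x)\bmod2$. The radical of $Q$ is $H^G$. The radical of $Q$ modulo $2$ is $R=(H/2H)^G$, on which $q$ is linear. Let $2^a$ be the exact power of $2$ dividing $d$.

**Proposition 4.1.** *The following are equivalent:*

- *(i) $q\ne0$ on $R$;*
- *(ii) $q\ne0$ on $H^G$;*
- *(iii) $N_1,N_2,N_4,\dots,N_{2^a}$ are all even and $N_{2^a}=2N_{2^{a+1}}$.*

*Proof.* We use induction on $a$. If $a=0$, then $R$ is the image of $\nu H\subset H^G$, and $q(\nu x)\equiv d\,(x,x)$. So Proposition 3.1 applies.

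Let $a\ge1$. The even Tate cohomology of $(D,S_+)$ with $\mathbb F_2$-coefficients is $R/\nu(H/2H)$. On it the square $x\mapsto x\cup\rho_*x$ is $q$, and the reductions of integral classes are the images of $H^G$. By Lemma 2.2, and since $e$ is odd, we may compute this square for $f^\flat$.

If $N_2$ is even, conditions (i) and (ii) for $f$ are therefore equivalent to the same conditions for $f_2$, and induction applies.

If $N_2$ is odd, let $\theta'$ and $\nu'$ belong to $f_2$. The square is given by (2.4) with $y=x$. Since $t^{d/2}=1$ for $f_2$, we can pair the terms $k$ and $k+d/2$. The square then reduces to $\frac d2\,\theta'(x,\nu'x)$ modulo $2$. By (1.2) and invariance, $\theta'(x,\nu'x)=-\theta'(x,\nu'x)$, so this vanishes. Thus (i), (ii) and (iii) all fail. ∎

**Lemma 4.2.** *Two quadratic refinements $q,q'$ of a skew lattice are equivalent under its isometry group in each of these cases:*

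- *(a) both are nonzero on the integral radical;*
- *(b) both vanish on the radical modulo $2$, and they have the same Arf invariant.*

*Proof.* (a) After an automorphism of the radical we may assume that $q=q'$ on it. Choose $r$ in the radical with $q(r)=1$. Choose an integral linear form $\varphi$ that vanishes on the radical and reduces to $q-q'$. The isometry $x\mapsto x+\varphi(x)r$ takes $q$ to $q'$.

(b) The transvections $x\mapsto x+Q(x,v)v$ are isometries. Their reductions generate the symplectic group of the nondegenerate quotient modulo $2$. That group is transitive on refinements with a given Arf invariant. ∎

**Proposition 4.3.** *Suppose $q=0$ on $R$, and let $c$ be the Arf invariant of $q$. Let $Q'$ be the intersection form of $f+z^2$. Then $Q'\otimes\mathbb Z_2$ is determined by the spectrum of $f+z^2$ and the form $\beta(f+z^2)$ of Theorem 3.3. If $U'$ is its unimodular Jordan constituent, then $c=0$ exactly when $\det U'\equiv\pm1 \pmod 8$.*

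*Proof.* The lattice $Q'$ is even. The spectrum gives its rank, nullity and signature, and $b(Q')=-\beta(f+z^2)$. So the first claim follows from Theorem 3.2.

The Seifert form of $f+z^2$ is $\pm\theta$ [Sa], so $q(x)=\frac12Q'(x,x)\bmod2$. Thus $c$ is the Arf invariant of $U'/2U'$. The lattice $U'$ is a sum of planes of determinant $-1$, which have Arf invariant $0$, and planes of determinant $3$, which have Arf invariant $1$. ∎

## 5. Some Sasakian-Einstein Links

We use the existence theorem of Liu, Sano and Tasin [LST].

**Theorem 5.1.** *Let $2\le a_0\le\dots\le a_n$. The link of $\sum z_i^{a_i}$ admits a Sasakian-Einstein metric if $1<\sum1/a_i<1+n/a_n$.*

**Proposition 5.2.** *For odd $m\ge5$ let $L_m$ be the link of $z_0^2+z_1^2+z_2^{m-1}+z_3^m+z_4^{m+1}$. Then $L_m$ is Sasakian-Einstein, and*
$$H_3(L_m)=\mathbb Z/m,\qquad\lambda=\langle-1/m\rangle,\qquad\sigma=\tfrac13(m^3-m)-(m-1).$$

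*Proof.* The inequality of Theorem 5.1 reduces to $m^2-4m+1>0$.

We have $d=m(m^2-1)/2$. If $k\mid d$ is prime to $m$, then $f_k$ contains $z_3^m$, whose exponent is prime to the others, so $\kappa_k=0$. If $p^s$ exactly divides $m$ and $k\in\{p,\dots,p^s\}$, then $f_k$ omits only $z_3$. Its only integral spectral number is $2$, so $\kappa_k=\tau_k=1$. Corollary 2.6 gives $H_3(L_m)=\mathbb Z/m$.

Take $k=p^s$ in Theorem 3.4. Then $E_k=(m^2-1)/2$. The other primes dividing $m$ contribute $m/p^s$ to $A_k$. For the remaining prime powers $q^l\mid d$ we have $N_{kq^l}=3$, except that the highest power of $2$ gives $N_{kq^l}=0$. So $A_k=2m/p^s$, and $E_kA_k\equiv-m/p^s \pmod p$. This is the $p$-part of $\langle-1/m\rangle$.

The spectrum consists of the numbers $1+x$, where $x=\frac i{m-1}+\frac jm+\frac k{m+1}$ and each fraction lies in $(0,1)$. By symmetry $\sigma=m(m-1)(m-2)-4g$, where $g$ counts the triples with $x<1$. Now
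$$mx=i+j+k+\frac i{m-1}-\frac k{m+1}.$$
So $x<1$ exactly when $i+j+k<m$, or when $i+j+k=m$ and $i<k$. Therefore $g=\binom{m-1}3+\frac14(m-1)(m-3)$, which gives the stated value of $\sigma$. ∎

**Proposition 5.3.** *Let $n\ge4$ be even and put $\epsilon=(-1)^{n/2}$. Let $p_2<\dots<p_n$ be primes congruent to $1$ modulo $4$, with $p_n/p_2<n/(n-1)$ and product $A$. The link of $z_0^2+z_1^2+\sum z_i^{2p_i}$ is Sasakian-Einstein. It has $\kappa_1=0$, $\lambda\cong\langle-\epsilon/2A\rangle$ and $\sigma\equiv\epsilon \pmod 8$.*

*Proof.* Theorem 5.1 applies because $\sum1/p_i\le(n-1)/p_2<n/p_n$.

We have $d=2A$, and all weights are odd. There is no integral spectral number, so $\kappa_1=0$. Since $N_2=0$, the 2-part of $\lambda$ is $\langle1/2\rangle$.

For $k=p_i$ we find $N_k=n$, $\kappa_k=1$, $\tau_k=\epsilon$, $E_k=A/p_i$ and $A_k=2$. Theorem 3.4 gives $\lambda=\langle\epsilon/2A\rangle$. This is isometric to $\langle-\epsilon/2A\rangle$, because $-1$ is a square modulo $2A$.

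Thus $Q$ and the lattice $\langle2\epsilon A\rangle$ have the same discriminant bilinear form. Their discriminant quadratic forms can differ only on $\mathbb Z/2$, so Milgram's formula gives $\sigma-\epsilon\in\{0,\pm2\}$ modulo $8$.

The symmetry $(j_i)\mapsto(2p_i-j_i)$ of the spectral numbers $1+\sum j_i/2p_i$ preserves their signs. It has one fixed point, of sign $\epsilon$. The Milnor number is $\mu=\prod(2p_i-1)\equiv1 \pmod 4$. Hence $\sigma\equiv\epsilon+\mu-1\equiv\epsilon \pmod 4$, and the claim follows. ∎

## 6. Proofs of the Main Theorems and Further Discussion

*Proof of Theorem A.* Part (1) is Corollary 2.6 with $i=N+1$, together with (2.1).

For $n\ge3$ the closed Milnor fibre is a parallelizable handlebody with $n$-handles only [Mi]. By Wall [Wa] and Levine [Le], it is determined up to oriented diffeomorphism by $Q$ for $n$ even, and by $(Q,q)$ for $n$ odd. Orthogonal sums correspond to connected sums of boundaries. Adding a hyperbolic plane, with $q=0$ on its standard basis when $n$ is odd, does not change the boundary.

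Let $n$ be even. The linking form was computed in Theorems 3.3 and 3.4. The radical of $Q$ contributes $\kappa_1(S^{n-1}\times S^n)$. By Theorem 3.2, the nondegenerate quotient of $Q$ and the lattice $\Lambda$ become isometric after adding even unimodular lattices. We may take these to be sums of hyperbolic planes and copies of $\pm E_8$. Comparing signatures proves (2).

Let $n$ be odd. A skew lattice is determined by its rank and cokernel, so after adding hyperbolic planes $Q$ is the form of the model stated in (3). If condition (iii) of Proposition 4.1 holds, then $q$ is nonzero on the integral radical, and Lemma 4.2(a) gives the first model. Otherwise $q$ vanishes on $R$, and Lemma 4.2(b) with Proposition 4.3 gives the second. ∎

*Proof of Theorem B.* We use the classification of Crowley and Nordström [CN]. A closed 2-connected 7-manifold with $H^4$ finite of odd order is determined by its linking form, its spin class $p_1/2$, and its Eells-Kuiper invariant. The last is $(p_W^2-\sigma(W))/8\in\mathbb Q/28\mathbb Z$, where $W$ is a spin coboundary and $p_W=p_1(W)/2$.

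For each odd $\ell$ there is a disc bundle over $S^4$ with Euler number $m$ and $p_W=\pm\ell m$. The case $\ell=1$ has boundary $P_m$. The boundary always has linking form $\langle-1/m\rangle$, zero spin class, and invariant $(\ell^2m-1)/8$.

By Proposition 5.2, $L_m$ has the same linking form. It has zero spin class and invariant $-\sigma/8$, because the Milnor fibre is parallelizable. The invariant of $\Sigma$ is $-1$. Hence
$$L_m\cong P_m\,\#\,\tfrac{m^3-m}{24}\Sigma ,$$
and this is $P_m$ when $672\mid m^3-m$, for example when $m=15$ or $49$.

More generally, $L_m$ is the bundle with parameter $\ell$ when $3\ell^2m\equiv m(4-m^2) \pmod{224}$. This is always solvable modulo $32$, since $(4-m^2)/3\equiv1 \pmod 8$. It is solvable modulo $7$ when $m\equiv0,\pm1,\pm2$. This proves (1).

For (2), the prime number theorem in arithmetic progressions gives infinitely many choices of primes in Proposition 5.3. Apply Theorem A(2) with $\Lambda=\langle2\epsilon A\rangle$. The link is the connected sum of a homotopy sphere with $\partial W(\Lambda)$, which is an $S^{n-1}$-bundle over $S^n$. Its homology $H_{n-1}=\mathbb Z/2A$ distinguishes the homotopy types. ∎

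Theorem A applies to every Einstein link, whatever the shape of the polynomial. In particular it identifies all the manifolds on the Johnson-Kollár list [JK], including the rational homology spheres of [BGN]. A frequent case is that $n$ is even and all weights are prime to $d$. Lemma 2.2 then gives at once
$$\operatorname{Tors}H_{n-1}(L)=\mathbb Z/d,\qquad\lambda\cong\langle w_0w_1\cdots w_n/d\rangle .$$

Some limits of these results should be stated. At the prime $2$ the answer is a finite recursion through genera of lattices, not a closed formula. We determine the manifold $L$, but not the knot $L\subset S^{2n+1}$, and we do not settle Orlik's stronger conjecture on the integral monodromy. Finally, links bound parallelizable manifolds, so sphere bundles with nonzero spin class cannot be reached this way.
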